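\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NI}{{\noindent}}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\BI}{{\rm BI}}
\newcommand{\res}{{\rm res}}
\newcommand{\mean}{{\rm mean}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{guess}[theorem]{Conjecture}

\begin{document}

\title[Non-separating hypersurfaces and bi-invariant metrics]
{Non-separating hypersurfaces and bi-invariant metrics on the group of
symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

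\begin{abstract}
Han conjectured that the Hofer metric on $\Ham(M,\omega)$ has no
bi-invariant extension to $\Symp_0(M,\omega)$ when $b_1(M)>0$, and he
proved such a statement for certain Finsler metrics on the standard
torus. We prove the conjecture, for all bi-invariant Finsler metrics,
on every closed K\"ahler manifold. We also prove it whenever a
symplectic vector field is transverse to a closed hypersurface, and for
weakly exact manifolds with nonzero Lefschetz pairing. The main tool is
a rigidity property of non-separating hypersurfaces that holds in every
closed symplectic manifold. It implies that $\Ham(M,\omega)$ has
infinite Hofer diameter whenever $b_1(M)>0$. Finally, we show that
$\Symp_0(M,\omega)$ has a $C^\infty$-continuous bi-invariant metric if
and only if $b_1(M)=0$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Results on the Hofer metric}
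This paper concerns the problem of extending bi-invariant metrics from
the Hamiltonian group $\Ham(M,\omega)$ to the identity component
$\Symp_0(M,\omega)$ of the symplectomorphism group. Throughout,
$(M,\omega)$ is a closed connected symplectic manifold of dimension
$2n$. The two groups differ exactly when $b_1(M)>0$. We identify a
bi-invariant metric $d$ with the conjugation-invariant norm $f\mapsto
d(id,f)$, and we write $\rho$ for the Hofer norm
$$\rho(f):=\inf\int_0^1(\max H_t-\min H_t)\,dt,$$
where $H$ runs over the Hamiltonians with time-1 map $f$. Our starting
point is the following conjecture.

\begin{guess}[Han, Conjecture 1.5 of \cite{H1}]\label{han}
If $b_1(M)>0$, then the Hofer metric is not the restriction of a
bi-invariant metric on $\Symp_0(M,\omega)$.
\end{guess}

The obstruction comes from the commutators
$[\phi,\psi]:=\phi\psi\phi^{-1}\psi^{-1}$, which are Hamiltonian for all
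$\phi,\psi\in\Symp_0(M,\omega)$. Every bi-invariant norm $\rho'$ on
$\Symp_0(M,\omega)$ satisfies
\begin{equation}\label{comm}
\rho'([\phi,\psi])\leqslant 2\rho'(\phi).
\end{equation}
Conjecture \ref{han} is therefore closely related to a notion and a
conjecture of Lalonde and Polterovich \cite{LP}.

\begin{definition}
An element $\phi\in\Symp_0(M,\omega)$ is bounded if the numbers
$\rho([\phi,f])$, $f\in\Ham(M,\omega)$, have a finite upper bound. The
bounded elements form a group $\BI_0(M,\omega)$ which contains
$\Ham(M,\omega)$.
\end{definition}

\begin{guess}[Bounded isometry conjecture]\label{bic}
Every bounded element of $\Symp_0(M,\omega)$ is Hamiltonian.
\end{guess}

By \eqref{comm}, a single unbounded element proves Conjecture \ref{han}
for $M$. So far both conjectures have been verified only in special
situations. Conjecture \ref{bic} is known for surfaces and products of
surfaces of positive genus \cite{LP}, for products of surfaces with a
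manifold of zero first Betti number \cite{LPe}, for the
Kodaira--Thurston manifold and linear forms on $\T^4$ \cite{H2}, and for
a further special class \cite{CP}. Conjecture \ref{han} is known in
addition when $M$ has a surface of positive genus as a factor, and when
an element of $\Symp_0(M,\omega)$ displaces a $\pi_1$-injective closed
Lagrangian submanifold of non-positive curvature \cite{H1,LP}.

We replace the Lagrangian submanifold by a hypersurface, and we need no
assumption on its fundamental group, on its dynamics, or on $M$. By a
\emph{hypersurface} we mean a closed, connected, cooriented submanifold
of codimension one. It is \emph{non-separating} if its complement is
connected.

\begin{thm}\label{displace}
Suppose that $\phi\in\Symp_0(M,\omega)$ displaces a non-separating
hypersurface. Then $\phi$ is unbounded. More precisely, for every $s>0$
there is $f\in\Ham(M,\omega)$ with $\rho(f)=s$ and
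$\rho([\phi,f])=2s$.
\end{thm}

Recall the Lefschetz pairing $\langle a,b\rangle:=\int_M a\cup
b\cup[\omega]^{n-1}$ on $H^1(M;\R)$. We say that $M$ is \emph{weakly
exact} if $[\omega]$ vanishes on $\pi_2(M)$, and \emph{negatively
monotone} if $c_1=\kappa[\omega]$ on $\pi_2(M)$ for some $\kappa<0$.

\begin{thm}\label{nehofer}
Assume that one of the following conditions holds.

\smallskip
\NI {\rm (a)} Some symplectic vector field on $M$ is transverse to a
hypersurface. This is the case if $(M,\omega)$ is a K\"ahler manifold
with $b_1>0$, or the product of such a manifold with an arbitrary closed
symplectic manifold.

\smallskip
\NI {\rm (b)} The Lefschetz pairing is not identically zero, and $M$ is
weakly exact or negatively monotone.

\smallskip
\NI Then there is $\phi\in\Symp_0(M,\omega)$ such that
$\sup\{\rho([\phi,\psi])\mid\psi\in\Symp_0(M,\omega)\}=\infty$.
Consequently Conjecture \ref{han} holds for $(M,\omega)$. In case {\rm
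(a)}, $\phi$ can be chosen unbounded.
\end{thm}

Thus Conjecture \ref{han} holds for all closed K\"ahler manifolds.
Condition (a) also covers Lefschetz fibrations with symplectic fibres
over surfaces of positive genus (Remark \ref{fibr}). Condition (b)
covers every symplectic form on $\T^{2n}$, linear or not.

For K\"ahler manifolds we can say more. Given a closed 1-form $\alpha$,
define $X_\alpha$ by $\iota_{X_\alpha}\omega=\alpha$, and let
$\phi_\alpha$ be the time-1 map of its flow. By the theory of the flux
homomorphism \cite{Ban}, the rule
$[\alpha]\mapsto\phi_\alpha\Ham(M,\omega)$ defines a surjective
homomorphism from $H^1(M;\R)$ to $\Symp_0(M,\omega)/\Ham(M,\omega)$,
whose kernel is the flux group $\Gamma$. Hence
$$B:=\{[\alpha]\in H^1(M;\R)\mid\phi_\alpha\text{ is bounded}\}$$
is a subgroup containing $\Gamma$, and Conjecture \ref{bic} says that
$B=\Gamma$. The next theorem confirms this near the origin.

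\begin{thm}\label{discrete}
If $(M,\omega)$ is a closed K\"ahler manifold, then $B$ is a discrete
subgroup of $H^1(M;\R)$.
\end{thm}

For tori, Theorem \ref{displace} gives the whole of Conjecture
\ref{bic}.

\begin{cor}
Equip $\T^{2n}=\R^{2n}/\Z^{2n}$ with any linear symplectic form, and let
$W$ be a closed symplectic manifold with $b_1(W)=0$, possibly a point.
Then Conjecture \ref{bic} holds for $\T^{2n}\times W$.
\end{cor}

\begin{proof}
Every coset of the Hamiltonian group contains a translation of the first
factor by some $v\in\R^{2n}$. If the coset is nontrivial, then
$v_i\notin\Z$ for some $i$. The translation then displaces
$\{x_i=0\}\times W$, so it is unbounded.
\end{proof}

As Han points out, the Hofer metric would extend if its diameter were
finite. Conjecture \ref{han} therefore contains the assertion that this
diameter is infinite whenever $b_1(M)>0$. We prove this assertion with
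no further hypothesis. We write $f_H$ for the time-1 map of $H$.

\begin{thm}\label{diameter}
Let $\theta:M\to\R/\Z$ be a smooth map which is not null-homotopic. Then
$$\rho(f_{h\circ\theta})=\max h-\min h\qquad\text{for all }h\in
C^\infty(\R/\Z).$$
In particular, if $b_1(M)>0$, then $\Ham(M,\omega)$ has infinite Hofer
diameter and contains an isometric copy of the normed space
$C^\infty(\R/\Z)/\R$.
\end{thm}

Infinite diameter is expected for every closed symplectic manifold. It
has been established under various conditions on $\pi_2(M)$ or on
quantum homology (see Schwarz \cite{Sch} and McDuff \cite{Mc}), and by
Usher \cite{U} when some nonconstant autonomous Hamiltonian has no
nonconstant contractible closed orbit. Feng and Zhang \cite{FZ} obtain
quasi-flats from families of heavy hypersurfaces. To our knowledge the
condition $b_1(M)>0$ alone was not known to suffice.

\begin{rmk}\label{open}\rm
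We do not prove Conjecture \ref{han} in full. Both conditions in Theorem
\ref{nehofer} force the Lefschetz pairing to be nonzero, so that theorem
says nothing when $b_1(M)=1$. Theorems \ref{diameter} and \ref{nocinf},
on the other hand, apply to every $M$ with $b_1(M)>0$.
\end{rmk}

\subsection{Results on other bi-invariant metrics}
Let $\mathcal A$ be the space of smooth functions on $M$ with zero mean.
A $\Ham(M,\omega)$-invariant norm on $\mathcal A$ assigns lengths to
Hamiltonian paths, and so defines a bi-invariant pseudo-metric. When the
latter is nondegenerate we call it a \emph{bi-invariant Finsler metric}.
The main theorem of \cite{H1} (Theorem 1.13 there) says that on the
standard torus such a metric does not extend, provided that the norm of
a function depends only on its distribution.

Finsler metrics have since been classified up to equivalence. Buhovsky
and Stoki\'c \cite{BS}, removing a continuity assumption from \cite{BO},
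proved that every invariant norm on $\mathcal A$ is bounded above by a
multiple of the $L_\infty$ norm. By Ostrover and Wagner \cite{OW}, such
a norm either is equivalent to the $L_\infty$ norm or gives the zero
pseudo-metric. We obtain the following extension of Han's theorem.

\begin{thm}\label{nefinsler}
Let $(M,\omega)$ satisfy {\rm (a)} or {\rm (b)} of Theorem
\ref{nehofer}; for example, let it be any closed K\"ahler manifold with
$b_1(M)>0$. Then no bi-invariant Finsler metric on $\Ham(M,\omega)$
extends to a bi-invariant metric on $\Symp_0(M,\omega)$.
\end{thm}

\begin{proof}
By the results just quoted, such a metric is bounded below by a positive
multiple of $\rho$. An extension would satisfy \eqref{comm}, contrary to
Theorem \ref{nehofer}.
\end{proof}

Call a metric on $\Symp_0(M,\omega)$ \emph{$C^k$-continuous} if
$C^k$-convergence implies convergence in the metric. Han showed that no
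bi-invariant metric is $C^1$-continuous when $M$ has a standard torus as
a factor \cite[Theorem 3.6 and Remark 3.8]{H1}. Here is the general
statement.

\begin{thm}\label{nocinf}
The group $\Symp_0(M,\omega)$ admits a $C^\infty$-continuous
bi-invariant metric if and only if $b_1(M)=0$.
\end{thm}

\NI \textbf{Organization of the paper:}

\smallskip

\NI In Section \ref{proof} we prove a general lower bound for the Hofer
norm and deduce Theorems \ref{displace}, \ref{nehofer}, \ref{discrete}
and \ref{diameter}. Section \ref{metrics} contains the proof of Theorem
\ref{nocinf}, which is independent of the rest.

\section{Proof of Theorem \ref{nehofer} and generalizations}\label{proof}

Our results on the Hofer metric rest on the following estimate and on
its proof.

\begin{thm}\label{general}
Let $\theta:M\to\R/\Z$ be a smooth map which is surjective on
fundamental groups, and put $\Sigma_p:=\theta^{-1}(p)$. Then for all
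$p,q\in\R/\Z$, all $\phi\in\Symp_0(M,\omega)$ and all $H\in
C^\infty(M)$,
$$\rho(f_H)\geqslant\min_{\phi(\Sigma_p)}H-\max_{\Sigma_q}H.$$
\end{thm}

As in \cite{LP} and \cite{H1}, we pass to a covering space. We shall
find a cyclic cover whose deck group fixes a primitive idempotent of
quantum cohomology. If the preimage of a fibre were not heavy for this
idempotent, then the idempotent would single out one of the pieces into
which the preimage cuts the cover. This is impossible, because the deck
group permutes these pieces freely.

\subsection{Spectral invariants and heavy sets}
We first state the Floer-theoretic results that we use. They hold for
all closed symplectic manifolds; in this generality the cited proofs
rely on virtual techniques.

Let $\Lambda$ be the Novikov field of series $\sum a_iT^{\lambda_i}$
with $a_i\in\Q$ and real exponents $\lambda_i\to+\infty$. Let
$QH(M)=H^*(M;\Q)\otimes\Lambda$, with the quantum product $*$. For
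nonzero $x=\sum x_iT^{\lambda_i}$ put $\nu(x):=-\min\{\lambda_i\mid
x_i\neq0\}$. Then $\exp\nu$ is a complete non-archimedean absolute value
on $\Lambda$ and a norm on $QH(M)$. The even part $QH^{ev}(M)$ is a
finite-dimensional commutative $\Lambda$-algebra. It is therefore the
product of the local algebras $e*QH^{ev}(M)$, where $e$ runs over its
finitely many \emph{primitive} idempotents.

A nonzero class $x\in QH(M)$ and a Hamiltonian $H$ have a spectral
invariant $c(x,H)\in\R$ with the following properties; see
\cite{Oh,FOOO} and \cite[\S2.2]{Mc}.

\smallskip
\NI (S1) We have $c(x,H+u(t))=c(x,H)+\int_0^1u(t)\,dt$. If each $H_t$
has zero mean, then $c(x,H)$ depends only on the class $\tilde f$ of the
flow in the universal cover of $\Ham(M,\omega)$, and we denote it by
$c(x,\tilde f)$.

\NI (S2) $c(x,0)=\nu(x)$, and
$c(x,H)-c(x,G)\leqslant\int_0^1\max(H_t-G_t)\,dt$.

\NI (S3) $c(x*y,\tilde f\tilde g)\leqslant c(x,\tilde f)+c(y,\tilde g)$
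whenever $x*y\neq0$.

\NI (S4) $c(\psi^*x,H\circ\psi)=c(x,H)$ for every symplectomorphism
$\psi$.

\NI (S5) There is a homomorphism $S$ from $\pi_1(\Ham(M,\omega))$ to the
units of $QH^{ev}(M)$, the Seidel representation, such that
$c(x,\lambda)=\nu(S(\lambda)*x)$.
\smallskip

For a nonzero idempotent $e\in QH^{ev}(M)$ and $H\in C^\infty(M)$, put
$$\mu_e(\tilde f):=\lim_{m\to\infty}\frac{c(e,\tilde f^m)}{m},\qquad
\zeta_e(H):=\lim_{m\to\infty}\frac{c(e,mH)}{m}.$$
By (S3), these limits exist, $\zeta_e(H)\leqslant c(e,H)$, and $\mu_e$
is subadditive on commuting elements. By (S1),
$\zeta_e(H)=\mu_e(\tilde f_H)+\mean(H)$, where the mean is taken with
respect to $\omega^n$. By (S2),
\begin{equation}\label{upper}
\mu_e(\tilde g)\leqslant\int_0^1\max G_t\,dt
\end{equation}
for every Hamiltonian $G$ of zero mean that generates $\tilde g$.

Following Entov and Polterovich \cite{EP}, a compact set $K$ is
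\emph{$e$-heavy} if $\zeta_e(H)\geqslant\min_KH$ for all $H\in
C^\infty(M)$. By (S4), a symplectomorphism that fixes $e$ takes
$e$-heavy sets to $e$-heavy sets.

Varolgunes \cite{V} associates with each compact set $K\subset M$ its
relative symplectic cohomology $SH_M(K;\Lambda)$, together with a
restriction map $\res_K:QH(M)\to SH_M(K;\Lambda)$. For an open set $U$,
let $\tau(U)$ consist of those $x\in QH(M)$ for which there is a compact
set $L\subset U$ such that $\res_K(x)=0$ for all compact $K$ disjoint
from $L$. We need two theorems about these objects. The first is part of
the Main Theorem of \cite{DGPZ}, and it builds on the Mayer--Vietoris
sequence of \cite{V}.

\begin{thm}[Dickstein--Ganor--Polterovich--Zapolsky \cite{DGPZ}]
\label{dgpz}
Each $\tau(U)$ is a graded ideal of $QH(M)$. If $U$ and $U'$ are
disjoint open sets, then $\tau(U\cup U')=\tau(U)+\tau(U')$ and
$\tau(U)*\tau(U')=0$.
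\end{thm}

\begin{thm}[Mak--Sun--Varolgunes, Theorem 1.7(A) and Remark 1.2 of
\cite{MSV}]\label{msv}
Let $e$ be a nonzero idempotent. A compact set $K$ is $e$-heavy if and
only if $\res_K(e)\neq0$.
\end{thm}

The spectral invariants of \cite{MSV} differ from ours by signs, but the
heavy sets are the same; see \cite[\S2.2]{MSV}. The next two lemmas are
where primitivity of $e$ is used.

\begin{lemma}\label{choose}
Let $e$ be primitive, and let $K$ be a compact set which is not
$e$-heavy. Suppose that $M\setminus K$ is the disjoint union of open
sets $U_1,\dots,U_k$. Then there is exactly one $j$ for which
$M\setminus U_j$ is not $e$-heavy.
\end{lemma}

\begin{proof}
We first check that a compact set $K'$ fails to be $e$-heavy if and only
if $e\in\tau(M\setminus K')$. If $e\in\tau(M\setminus K')$, then
$\res_{K'}(e)=0$ and Theorem \ref{msv} applies. Conversely, suppose that
$\zeta_e(H)<t<\min_{K'}H$ for some $H$ and $t$, and put
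$L:=\{H\leqslant t\}\subset M\setminus K'$. The function $H$ shows that
no compact set disjoint from $L$ is $e$-heavy. By Theorem \ref{msv}, $e$
restricts to zero on all such sets, so $e\in\tau(M\setminus K')$.

It remains to show that $e\in\tau(U_j)$ for exactly one $j$. Since
$e\in\tau(M\setminus K)$, Theorem \ref{dgpz} gives $e=x_1+\dots+x_k$
with $x_j\in\tau(U_j)$. After taking even parts and multiplying by $e$,
we may assume that all $x_j$ lie in the local ring $e*QH^{ev}(M)$. Their
sum is the unit of this ring, so some $x_j$ is invertible in it. Hence
$e\in\tau(U_j)$. If also $e\in\tau(U_i)$ with $i\neq j$, then $e=e*e=0$
by Theorem \ref{dgpz}, which is absurd.
\end{proof}

The invariant $\mu_e$ need not descend to $\Ham(M,\omega)$, but its
symmetrization does. The case where $e*QH^{ev}(M)$ is a field is
discussed in \cite{Mc}.

\begin{lemma}\label{loops}
If $e$ is primitive, then $\rho(f)\geqslant\mu_e(\tilde f)+\mu_e(\tilde
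f^{-1})$ for every $f\in\Ham(M,\omega)$ and every lift $\tilde f$ of $f$
to the universal cover.
\end{lemma}

\begin{proof}
Let $\lambda\in\pi_1(\Ham(M,\omega))$. Then $y:=S(\lambda)*e$ is a unit
of the local algebra $A:=e*QH^{ev}(M)$, and $c(e,\lambda^m)=\nu(y^m)$
for all $m\in\Z$ by (S5). Since $A$ is local, the minimal polynomial of
$y$ over $\Lambda$ is a power of an irreducible polynomial. Since
$\Lambda$ is complete, its absolute value extends uniquely to a
splitting field, and so all roots of this polynomial have the same
absolute value $\exp s$. Over the splitting field, put the operator of
multiplication by $y$ in Jordan form. Integers have absolute value at
most 1, so the $m$-th power of this operator has norm $\exp(ms+O(1))$
for $m\in\Z$. All norms on $A$ are equivalent, and therefore
$\nu(y^m)=ms+O(1)$. It follows that
$$\mu_e(\lambda)+\mu_e(\lambda^{-1})=s-s=0.$$

Now let $G$ be any Hamiltonian of zero mean with time-1 map $f$, and let
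$\tilde g$ be the class of its flow. Then $\tilde f=\lambda\tilde g$ for
a loop $\lambda$, which is central in the universal cover. Subadditivity
and \eqref{upper} give
$$\mu_e(\tilde f)+\mu_e(\tilde f^{-1})\leqslant\mu_e(\tilde
g)+\mu_e(\tilde g^{-1})\leqslant\int_0^1(\max G_t-\min G_t)\,dt.$$
Take the infimum over $G$.
\end{proof}

\subsection{Cyclic covers}
Let $\theta$ be as in Theorem \ref{general}. For $k\geqslant1$, consider
the connected $k$-fold cover
$$\pi:M_k:=\{(x,s)\in M\times\R/k\Z\mid\theta(x)=s\bmod1\}\to M,$$
with the symplectic form $\pi^*\omega$. Put $\theta_k(x,s):=s$. The deck
group is generated by the symplectomorphism $\sigma(x,s):=(x,s+1)$. We
write $b(\cdot)$ for the sum of the Betti numbers.

\begin{lemma}\label{betti}
For all sufficiently large $k$ we have $b(M_k)<k\,b(M)$.
\end{lemma}

\begin{proof}
Let $C$ be the rational cellular chain complex of the infinite cyclic
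cover. It is a finitely generated free complex over the principal ideal
domain $R=\Q[t,t^{-1}]$. Hence it is a direct sum of $l$ shifted copies
of $R$ and finitely many two-term complexes $R\xrightarrow{P_j}R$, where
the $P_j$ are nonzero polynomials. The chain complex of $M_k$ is
$C\otimes_RR/(t^k-1)$, so
$$b(M_k)=kl+2\sum_j\deg\gcd(P_j,t^k-1)\leqslant kl+2\sum_j\deg P_j.$$
Since $H_0(C)=R/(t-1)$, some $P_j$ vanishes at $1$. The case $k=1$ of
the formula then gives $b(M)\geqslant l+2$, and the lemma follows.
\end{proof}

\begin{thm}\label{heavy}
For every sufficiently large prime $k$ there is a primitive idempotent
$e\in QH^{ev}(M_k)$ such that $\pi^{-1}(\Sigma_p)$ is $e$-heavy for all
$p\in\R/\Z$.
\end{thm}

\begin{proof}
Let $k$ be a prime as in Lemma \ref{betti}. The algebra automorphism
$\sigma^*$ of $QH(M_k)$ permutes the primitive idempotents. Suppose that
it fixes none of them. As $k$ is prime, the deck group then permutes the
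summands of $QH(M_k)=\bigoplus_e e*QH(M_k)$ freely, and the invariant
subspace has dimension $b(M_k)/k$. But the invariant subspace is
isomorphic to $H^*(M;\Lambda)$, which has dimension $b(M)$. This
contradicts Lemma \ref{betti}. So there is a primitive idempotent $e$
with $\sigma^*e=e$.

The complement of $\pi^{-1}(\Sigma_p)$ is the disjoint union of the open
sets
$$U_j:=\theta_k^{-1}\big((p+j,\,p+j+1)\big),\qquad j\in\Z/k\Z,$$
and $\sigma(U_j)=U_{j+1}$. If $\pi^{-1}(\Sigma_p)$ were not $e$-heavy,
Lemma \ref{choose} would give a unique $j$ such that $M_k\setminus U_j$
is not $e$-heavy. Since $\sigma$ fixes $e$, the index $j+1$ would have
the same property, a contradiction.
\end{proof}

We also need the admissible lifts of \cite{LP} and \cite[Lemma
2.1]{H1}. If $H_t$ generates $f\in\Ham(M,\omega)$, then the time-1 map
$f'$ of $H_t\circ\pi$ depends only on $f$, because the orbits of
Hamiltonian loops are contractible. Since $H_t$ and $H_t\circ\pi$ have
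the same oscillation,
\begin{equation}\label{lift}
\rho(f)\geqslant\rho(f'),
\end{equation}
where the right-hand side is the Hofer norm on $M_k$.

\bigskip

\NI \textbf{Proof of Theorem \ref{general}.} Take $k$ and $e$ from
Theorem \ref{heavy}. Lifting a symplectic isotopy from $id$ to $\phi$,
we obtain a lift $\phi'\in\Symp_0(M_k,\pi^*\omega)$ of $\phi$. It acts
trivially on cohomology, so the set
$\pi^{-1}(\phi(\Sigma_p))=\phi'(\pi^{-1}(\Sigma_p))$ is $e$-heavy. By
\eqref{lift}, Lemma \ref{loops} and the definition of heaviness,
$$\rho(f_H)\geqslant\rho(f_{H\circ\pi})\geqslant
\zeta_e(H\circ\pi)+\zeta_e(-H\circ\pi)\geqslant
\min_{\phi(\Sigma_p)}H-\max_{\Sigma_q}H.$$
This is the required estimate. \QED

\NI \textbf{Proof of Theorem \ref{diameter}.} Write $\theta=d\cdot
\theta_0$, where $d$ is a positive integer and $\theta_0$ is surjective
on fundamental groups. This reduces us to the case $d=1$. The inequality
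$\rho(f_{h\circ\theta})\leqslant\max h-\min h$ is clear. The opposite
one is Theorem \ref{general} with $\phi=id$, where $p$ is a maximum
point and $q$ a minimum point of $h$. Functions of $\theta$ Poisson
commute, so $h\mapsto f_{h\circ\theta}$ is a homomorphism, and hence an
isometric embedding of $C^\infty(\R/\Z)/\R$. \QED

\NI \textbf{Proof of Theorem \ref{displace}.} Let $\Sigma$ be the
displaced hypersurface. Let $\theta:M\to\R/\Z$ increase from $0$ to $1$
across a collar of $\Sigma$ and vanish elsewhere, with
$\Sigma=\theta^{-1}(\frac12)$. Some loop crosses $\Sigma$ exactly once,
so $\theta$ is surjective on fundamental groups.

Choose a neighbourhood $U$ of $\Sigma$ with $\phi(U)\cap U=\emptyset$,
and a function $H:M\to[0,s]$ which is supported in $U$ and equals $s$ on
$\Sigma$. The functions $H$ and $H\circ\phi^{-1}$ have disjoint
supports, so $[\phi,f_H]$ is the time-1 map of $H\circ\phi^{-1}-H$. This
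function equals $s$ on $\phi(\Sigma)$ and $-s$ on $\Sigma$. By Theorem
\ref{general},
$$2s\leqslant\rho([\phi,f_H])\leqslant\rho(\phi
f_H\phi^{-1})+\rho(f_H^{-1})=2\rho(f_H)\leqslant2s.$$
So equality holds throughout. \QED

\subsection{Transverse hypersurfaces and K\"ahler manifolds}
If a symplectic vector field $X$ is transverse to a hypersurface
$\Sigma$, then the closed form $\iota_X\omega^n$ restricts to a volume
form on $\Sigma$. By Stokes' theorem $\Sigma$ is non-separating. The
next lemma produces such hypersurfaces in K\"ahler manifolds.

\begin{lemma}\label{kahler}
Let $\alpha$ be a nonzero harmonic 1-form on a closed K\"ahler manifold
$(M,\omega,J)$. Then $X_\alpha$ is transverse to some hypersurface.
\end{lemma}

\begin{proof}
Put $\beta:=\alpha\circ J$. By Hodge theory, $\eta:=\alpha-i\beta$ is a
closed holomorphic 1-form. Its zero set $Z$ is a proper analytic subset
of $M$, and
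$$\beta(X_\alpha)=\omega(X_\alpha,JX_\alpha)>0\quad\text{on
}M\setminus Z.$$
A local primitive of $\eta$ is locally constant on the analytic set $Z$,
where its differential vanishes. The local primitives which vanish on
$Z$ therefore patch together, and $\beta$ is exact on a neighbourhood
$N$ of $Z$.

Let $V$ be the kernel of $H^1(M;\R)\to H^1(N;\R)$. It contains $[\beta]$
and is spanned by rational classes. Represent a basis of $V$ by closed
forms $\beta_1,\dots,\beta_m$ which vanish near $Z$. For small
$\varepsilon_i$, the form $\beta':=\beta+\sum\varepsilon_i\beta_i$
vanishes at the points of $Z$ and satisfies $\beta'(X_\alpha)>0$ on
$M\setminus Z$. We choose the $\varepsilon_i$ so that $[\beta']$ is
rational. Then a positive multiple of $\beta'$ equals $d\theta$ for a
nonconstant map $\theta:M\to\R/\Z$. By Sard's theorem $\theta$ has a
nonempty regular fibre. This fibre misses $Z$, so $X_\alpha$ is
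transverse to each of its components.
\end{proof}

\NI \textbf{Proof of Theorem \ref{nehofer} in case (a).} Let $X$ be
transverse to $\Sigma$. For small $t>0$, the time-$t$ map of $X$
displaces the non-separating hypersurface $\Sigma$, so it is unbounded
by Theorem \ref{displace}. By \eqref{comm}, $\rho$ does not extend.
Lemma \ref{kahler} shows that (a) holds for K\"ahler manifolds with
$b_1>0$. It passes to products with any $W$, since $(X,0)$ is transverse
to $\Sigma\times W$. \QED

\NI \textbf{Proof of Theorem \ref{discrete}.} Identify $H^1(M;\R)$ with
the space of harmonic 1-forms, and fix a norm on it. Given $\alpha_0$ of
norm one, Lemma \ref{kahler} provides a hypersurface $\Sigma$ and a
compact collar of it, with normal coordinate $r$, on which
$dr(X_{\alpha_0})>0$. This inequality persists for all $\alpha$ in a
neighbourhood $\mathcal O$ of $\alpha_0$ in the unit sphere. Hence there
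is $\varepsilon>0$ such that $\phi_{t\alpha}$ displaces $\Sigma$ for all
$\alpha\in\mathcal O$ and $0<t<\varepsilon$. These maps are unbounded by
Theorem \ref{displace}. Finitely many sets $\mathcal O$ cover the unit
sphere, so $0$ is an isolated point of the group $B$. \QED

\begin{rmk}\label{fibr}\rm
Let $P$ be a smooth map from $M$ onto a closed oriented surface. Suppose
that over some non-separating simple closed curve $C$ it is a submersion
with symplectic fibres. Choose a closed 1-form $\eta$ on the surface
whose restriction to $C$ has no zeros. The characteristic line field of
$P^{-1}(C)$ is transverse to the fibres, so $P^*\eta$ does not vanish on
it. Equivalently, $X_{P^*\eta}$ is transverse to $P^{-1}(C)$. Thus (a)
holds.
\end{rmk}

\begin{rmk}\rm
If $X_\alpha$ is transverse to $\Sigma$, then $\alpha$ has nonzero
integral over every closed characteristic of $\Sigma$, so none of them
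is contractible. This is the setting of Usher's estimates \cite{U}, and
we expect that his method gives another proof of case (a). In Theorems
\ref{displace} and \ref{diameter}, and in case (b), nothing is assumed
about the characteristics.
\end{rmk}

\subsection{Manifolds with nonzero Lefschetz pairing}
In case (b) we detect the Hofer norm of a commutator by its Calabi
invariant. Lower bounds of this kind go back to Ostrover \cite{Os}, and
commutators with large Calabi invariant were used by Kawasaki and Kimura
\cite{KK} to show that certain quasimorphisms do not extend to
$\Symp_0$. Theorem \ref{heavy} lets us apply the idea to Hamiltonians
that merely vanish near a fibre of $\theta$.

We use the following result of Schwarz \cite{Sch} and McDuff
\cite[Theorem 1.1 and Remark 1.4(iii)]{Mc}: on a closed weakly exact or
negatively monotone manifold, $\mu_1(\tilde g)$ depends only on the
endpoint $g$ of $\tilde g$. Here $1$ is the unit of quantum cohomology.
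By \eqref{upper}, it follows that $\mu_1(\tilde g)\leqslant\rho(g)$.

\begin{lemma}\label{calabi}
Let $M$ be weakly exact or negatively monotone, and let $\theta$ be as
in Theorem \ref{general}. Suppose that the functions $H_t$, $0\leqslant
t\leqslant1$, vanish on a common neighbourhood of $\Sigma_0$. Then
$$\rho(f_H)\geqslant|m|,\qquad\text{where }
m:=\int_0^1\mean(H_t)\,dt.$$
\end{lemma}

\begin{proof}
Take $k$ and $e$ from Theorem \ref{heavy}, and put
$K:=\pi^{-1}(\Sigma_0)$. Let $\tilde g$ be the class of the flow of
$H_t\circ\pi$, with endpoint $g$. For each $N\in\Z$, the element $\tilde
g^N$ is generated by a Hamiltonian $F_t$ which vanishes near $K$ and
satisfies $\int_0^1\mean(F_t)\,dt=Nm$. Choose $G\in C^\infty(M_k)$ with
$G=0$ on $K$ and $G\leqslant F_t$ for all $t$. Since $K$ is $e$-heavy,
$$c(e,\tilde g^N)+Nm=c(e,F)\geqslant
c(e,G)\geqslant\zeta_e(G)\geqslant0.$$
Letting $N\to\pm\infty$, we get $\mu_e(\tilde g^{\pm1})\geqslant\mp m$.
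By (S2) and (S3), $c(e,\cdot)\leqslant c(1,\cdot)+\nu(e)$, and so
$\mu_e\leqslant\mu_1$. The cover $M_k$ is again weakly exact or
negatively monotone. Therefore
$$\rho(g)=\rho(g^{\pm1})\geqslant\mu_1(\tilde g^{\pm1})\geqslant\mp m,$$
and \eqref{lift} completes the proof.
\end{proof}

\NI \textbf{Proof of Theorem \ref{nehofer} in case (b).} Primitive
integral classes span $H^1(M;\R)$. So we can find a closed 1-form
$\alpha$ and a map $\theta$ as in Theorem \ref{general} with
$\langle[\alpha],[d\theta]\rangle\neq0$. Let $u:\R/\Z\to\R/\Z$ be a
smooth map of degree one which is constant near $0$, and put
$\beta:=d(u\circ\theta)$. This form is cohomologous to $d\theta$ and
vanishes near $\Sigma_0$. Let $\psi_t$ be the flow of $X_\beta$. For
small $\varepsilon>0$, put $\phi:=\phi_{\varepsilon\alpha}$ and
$$F:=-\int_0^\varepsilon\beta(X_\alpha)\circ\phi_{-s\alpha}\,ds.$$
Then $F$ vanishes near $\Sigma_0$, and Cartan's formula gives
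$(\phi^{-1})^*\beta=\beta+dF$. The identity
$\beta(X_\alpha)\,\omega^n=n\,\beta\wedge\alpha\wedge\omega^{n-1}$ shows
that
$$\int_MF\,\omega^n=\varepsilon n\,\langle[\alpha],[\beta]\rangle\neq0.$$

The isotopy $\phi\psi_t\phi^{-1}$ is the flow of $X_{\beta+dF}$. Hence
$g_t:=\psi_t^{-1}\phi\psi_t\phi^{-1}$ is the Hamiltonian isotopy
generated by $F\circ\psi_t$. These functions all have the same mean as
$F$. They vanish on a common neighbourhood of $\Sigma_0$, because
$\psi_t$ is the identity near $\Sigma_0$. After rescaling time, Lemma
\ref{calabi} yields
$$\rho([\phi,\psi_t^{-1}])=\rho(g_t)\geqslant t\,|\mean(F)|\qquad
\text{for all }t>0.$$
The right-hand side tends to infinity, and by \eqref{comm} the Hofer
metric does not extend. \QED

\section{Bi-invariant metrics on $\Symp_0(M,\omega)$}\label{metrics}

We now consider arbitrary bi-invariant metrics. The only rigidity we use
is the theorem of Eliashberg and Polterovich \cite[Theorem 1.3.A]{ElP}:
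for every bi-invariant metric on $\Ham(M,\omega)$, the Hamiltonian
diffeomorphisms that displace a given nonempty open set have norms
bounded away from zero. Han's proof for the torus conjugates a small
translation by a steep shear. We observe that a similar shear can be
supported near a single loop.

\begin{thm}\label{jump}
If $b_1(M)>0$, then there is a smooth symplectic flow $\phi_t$ on $M$
such that every bi-invariant norm $\rho'$ on $\Symp_0(M,\omega)$
satisfies $\liminf_{t\to0^+}\rho'(\phi_t)>0$.
\end{thm}

\begin{proof}
Choose an embedded loop $C$ which is nontrivial in $H_1(M;\R)$. It is
isotropic and has trivial symplectic normal bundle. So it has a
neighbourhood
$$V=\R/\Z\times(-2\varepsilon,2\varepsilon)\times D\ni(x,y,z),\qquad
\omega=dx\wedge dy+\omega_0,$$
where $(D,\omega_0)$ is a standard ball of dimension $2n-2$. Take a
closed 1-form $\alpha$ on $M$ with the same period on $C$ as $-dx$.
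After adding an exact form and shrinking $V$, we may assume that
$\alpha=-dx$ on $V$. Then $X_\alpha=\partial_y$ on $V$. Let $\phi_t$ be
the flow of $X_\alpha$.

Let $H:=u(y)\chi(z)$, where $u$ is supported in
$(-\varepsilon,\varepsilon)$ with $u''(0)=\frac12$, and $\chi$ is
compactly supported in $D$ and equals $1$ near the centre. For
$0<t<\varepsilon$, the function $H\circ\phi_t^{-1}=u(y-t)\chi(z)$
Poisson commutes with $H$. Hence $[\phi_t,f_{H/t}]$ is the time-1 map of
$$G^t:=\frac{u(y-t)-u(y)}{t}\,\chi(z).$$
As $t\to0$, these functions converge in $C^\infty$ to
$G:=-u'(y)\chi(z)$. The map $f_G$ rotates $C$ by half a turn, so it
displaces the closure of a small open ball $U$. Therefore
$[\phi_t,f_{H/t}]$ displaces $U$ for all small $t>0$. By the theorem of
Eliashberg and Polterovich and \eqref{comm}, there is $\delta>0$ such
that
$$2\rho'(\phi_t)\geqslant\rho'([\phi_t,f_{H/t}])\geqslant\delta$$
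for all small $t>0$.
\end{proof}

\NI \textbf{Proof of Theorem \ref{nocinf}.} If $b_1(M)=0$, then
$\Symp_0(M,\omega)=\Ham(M,\omega)$, and the Hofer metric is
$C^1$-continuous \cite[Proposition 3.2]{H1}. If $b_1(M)>0$, then the
flow in Theorem \ref{jump} tends to $id$ in $C^\infty$ as $t\to0$, but
it does not tend to $id$ in any bi-invariant metric. \QED

We close with a case of Conjecture \ref{han} that these methods do not
reach.

\begin{question}\rm
Does $\Symp_0(M,\omega)$ contain an unbounded element whenever
$b_1(M)=1$?
\end{question}

\end{document}
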